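\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Epi}{\mathrm{Epi}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Sel}{\mathrm{Sel}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{mydef}[lemma]{Definition}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Weak approximation on the norm one torus of a tetrahedral field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula for the number of $A_4$-quartic fields of bounded discriminant whose norm one torus satisfies weak approximation, and we do the same for the sextic and the Galois fields with group $A_4$. We deduce the asymptotic number of quartic fields that fail the Hasse norm principle. We also obtain the asymptotic number of twist classes of tetrahedral newforms of weight one and bounded level.
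\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a number field and let $T_K = R^1_{K/\Q}\mathbb{G}_m$ be the torus cut out by the equation $N_{K/\Q}(x) = 1$. Call $K$ \emph{tetrahedral} if its normal closure has Galois group $A_4$. Such a field has degree $4$, $6$ or $12$. We ask how often the rational points of $T_K$ are dense in its local points as $K$ runs through the tetrahedral fields.

\begin{mydef}
The torus $T_K$ satisfies \emph{weak approximation} if $T_K(\Q)$ is dense in $\prod_v T_K(\Q_v)$.
\end{mydef}

For every finite abelian group $A$, Koymans and Rome \cite{KR} found an asymptotic formula for the number of $A$-extensions of $\Q$ with this property, refining density results of Frei--Loughran--Newton \cite{FLN}. They also raised the problem for non-abelian extensions. Their method starts from a parametrisation of the fields by tuples of squarefree integers. For $A_4$ no such parametrisation is known, because the $2$-torsion in the class group of the cubic resolvent intervenes. Our main result solves the problem for this group.

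\begin{theorem}
\label{thm:main}
Let $\epsilon > 0$ and $X \geq 100$. The number of $A_4$-quartic fields $K$ with $|\textup{Disc}(K)| \leq X$ such that $T_K$ satisfies weak approximation is
\[
C X^{1/2} (\log X)^{1/2} + O_\epsilon\left(X^{1/2} (\log X)^{\epsilon}\right),
\]
where
\[
C = \frac{25}{81\sqrt{2\pi}} \prod_p \left(1 - \frac{1}{p}\right)^{3/2} \left(1 + \frac{3 + 2\chi_{-3}(p)}{2p}\right).
\]
\end{theorem}

The other two degrees are covered by the next theorem. The case $d = 12$ is the exact analogue for $A_4$ of the main theorem of \cite{KR}.

\begin{theorem}
\label{thm:galois}
Let $d \in \{6, 12\}$, and put $a_6 = 1/2$ and $a_{12} = 1/6$. There is $C_d > 0$ such that the number of tetrahedral fields $K$ of degree $d$ with $|\textup{Disc}(K)| \leq X$ for which $T_K$ satisfies weak approximation is asymptotic to $C_d X^{a_d} (\log X)^{-1/2}$.
\end{theorem}

For comparison, the total number of $A_4$-quartic fields was bounded by $O(X^{5/6 + \epsilon})$ by Wong \cite{Wong} and by $O(X^{0.779})$ by Bhargava--Shankar--Taniguchi--Thorne--Tsimerman--Zhao \cite{BSTTTZ}. Loughran--Paterson \cite{LP} gave a lower bound of order $X^{1/2}\log X$. We know of no better upper bound in the literature for the subfamily in Theorem \ref{thm:main}.

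\subsection{The Hasse norm principle}
The field $K$ satisfies the \emph{Hasse norm principle} if every element of $\Q^\times$ that is everywhere locally a norm from $K$ is a global norm. A tetrahedral field fails it precisely when $T_K$ satisfies weak approximation (see Section \ref{sec:crit}).

The principle always holds in prime degree, so four is the first degree in which it can fail. By a theorem of Kunyavski\u{\i} \cite{Kun}, a quartic field that fails it is biquadratic or tetrahedral. Rome \cite{Rome} showed that the number of biquadratic failures is asymptotic to $C_0\sqrt{X \log X}$ for an explicit $C_0 > 0$. Theorem \ref{thm:main} therefore completes the count in degree four.

\begin{corollary}
The number of quartic fields of absolute discriminant at most $X$ that fail the Hasse norm principle is asymptotic to $(C + C_0)\sqrt{X \log X}$.
\end{corollary}

The Hasse norm principle for $A_4$-quartic extensions of global function fields has recently been studied by Deopurkar--Newton--Thatte--Winter \cite{DNTW}.

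\subsection{Modular forms of weight one}
A newform of weight one is \emph{tetrahedral} if its Artin representation has projective image $A_4$. The problem of counting the non-dihedral newforms of weight one goes back to Serre \cite{Serre}; see \cite{Duke, BG} for upper bounds. The local condition that decides weak approximation also decides whether a tame prime divides the minimal level once or twice. This leads to the following result.

\begin{theorem}
\label{thm:forms}
There is an explicit $C_{\textup{tet}} > 0$ such that the number of tetrahedral newforms of weight one and level at most $X$, counted up to twist by Dirichlet characters, is
\[
C_{\textup{tet}} X (\log X)^{1/2} + O_\epsilon\left(X (\log X)^\epsilon\right).
\]
\end{theorem}

\subsection{Proof structure}
Weak approximation holds exactly when all decomposition groups are cyclic. In Section \ref{sec:par} we describe a tetrahedral field by a cubic character $\chi$ together with a cohomology class. Let $f$ and $n$ be the products of the tame primes with inertia of order $3$ and $2$ respectively. Cyclicity imposes one sign condition at each prime dividing $n$, and we expand these conditions as a sum over factorisations of $n$. A reciprocity law, proved in Section \ref{sec:crit}, lets us move the signs onto the smaller factor. Poisson summation then turns the sum over the larger factor into a sum of Frobenius traces of another tetrahedral field (Section \ref{sec:charsum}). These traces oscillate on average, by a large sieve of the kind introduced by Duke--Kowalski \cite{DK} (Section \ref{sec:osc}).

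This argument gives nothing when $n$ is small. That range is governed by the $2$-torsion in class groups of cyclic cubic fields, and we cannot afford to lose even a factor $(\log X)^{1/2}$ in its average. Section \ref{sec:torsion} shows that the average is bounded. As in \cite{BSTTTZ}, we represent each class by a small element of square norm. We choose that element in the square root of the inverse different, fix its coordinates, and let the field vary. The condition that the norm be a square then becomes a conic.

The main theorems are deduced in Section \ref{sec:explicit}.

\begin{remark}
We work only over $\Q$. The method does not reach the normal closures of $S_4$-quartic or $S_5$-quintic fields. In Theorem \ref{thm:forms} it is essential that we count up to twist: counting all newforms would require a version of Theorem \ref{thm:torsion} weighted by the divisor function of the conductor.
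\end{remark}

\subsection{Equidistribution of Frobenius}
Let $V \subset A_4$ be the Klein four group. At a tame prime with inertia group $I$ of order $2$, Frobenius lies in $V/I$, and the decomposition group is cyclic if and only if Frobenius is trivial there. Theorem \ref{thm:technical} counts fields with a weight $t \in [0, 1]$ at each prime where it is non-trivial. The resulting Euler factor is
\[
1 + \frac{1 + \chi_{-3}(p)}{p} + \frac{1 + t}{2} \cdot \frac{1}{p},
\]
just as if these Frobenius elements were independent and uniformly distributed. Our theorems use $t = 0$. The case $t = 1$ shows that the total number of $A_4$-quartic fields is asymptotic to a constant times $X^{1/2}\log X$, as Malle's conjecture predicts (see \cite{LS}). So the proportion that fail the Hasse norm principle is asymptotic to a constant times $(\log X)^{-1/2}$.

\subsection{Notations and conventions}
\begin{itemize}
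\item Fields are counted up to isomorphism. Euler products are taken in increasing order of $p$.
\item For each place $v$ of $\Q$ we fix a decomposition group $G_v \subset G_\Q$. A subscript $v$ on a homomorphism or cohomology class denotes restriction to $G_v$.
\item We write $\chi_{-3}$ and $\chi_{-4}$ for the non-trivial Dirichlet characters modulo $3$ and $4$, and $\omega(n)$ for the number of prime factors of $n$. We set $0^0 = 1$.
\item Implied constants may depend on $\epsilon$.
\end{itemize}

\section{Parametrisation of tetrahedral extensions}
\label{sec:par}
Write $A_4 = V \rtimes \mu_3$. A tetrahedral field of given degree corresponds to exactly $24 = |\mathrm{Aut}(A_4)|$ elements of $\Epi(G_\Q, A_4)$.

Let $\chi \colon G_\Q \to \mu_3$ be a non-trivial character with cyclic cubic field $F$. Let $V_\chi$ be the group $V$ with $G_\Q$ acting through $\chi$. The homomorphisms $G_\Q \to A_4$ lifting $\chi$ are the cocycles with values in $V_\chi$. Hence each $x \in H^1(\Q, V_\chi)$ corresponds to four homomorphisms, conjugate under $V$, and these are surjective if and only if $x \neq 0$. Similarly, a local pair $(\chi_v, x_v)$ corresponds to $4/|H^0(\Q_v, V_\chi)|$ homomorphisms $G_v \to A_4$.

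Let $p \geq 5$. If $\chi_p \neq 1$, then $H^1(\Q_p, V_\chi) = 0$ by local duality and the Euler characteristic formula, and the decomposition group has order $3$. If $\chi_p = 1$, then $H^1(\Q_p, V_\chi) = \Hom(G_p, V) \cong V^2$, the two coordinates being the images of a generator of tame inertia and of a Frobenius. For ramified $x_p$ we put
\[
e_p(x_p) =
\begin{cases}
1 & \text{if the image of } x_p \text{ is cyclic}, \\
-1 & \text{otherwise.}
\end{cases}
\]
Among the four classes with a given non-zero image of inertia, each sign occurs twice.

The module induced from the trivial $G_F$-module $\Z/2\Z$ is $\Z/2\Z \oplus V_\chi$. Shapiro's lemma and Kummer theory therefore give
\[
H^1(\Q, V_\chi) \cong \ker\left(N \colon F^\times/F^{\times 2} \to \Q^\times/\Q^{\times 2}\right).
\]
Let $\Sel(F)$ be the subgroup of classes with even valuation at every finite prime, and write $h(F)$ or $h(\chi)$ for its order. One has $h(F) = 4|\mathrm{Cl}(F)[2]|$. A class of square norm has at most four possible patterns of valuations modulo $2$ above any rational prime. So for every finite set $T$ of places containing $2$,
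\begin{equation}
\label{eq:crude}
\#\{x \in H^1(\Q, V_\chi) \text{ unramified outside } T\} \leq 4^{|T|} h(\chi).
\end{equation}

For $y \in H^1(\Q, V_\chi)$, let $\varrho_y$ be the composite of the associated homomorphism with the irreducible three-dimensional representation of $A_4$. It is induced from a character of $G_F$, it has trivial determinant, and it is irreducible if $y \neq 0$. Its trace of Frobenius at an unramified prime is
\begin{equation}
\label{eq:trace}
a_y(p) =
\begin{cases}
0 & \text{if } \chi_p \neq 1, \\
3 & \text{if } \chi_p = 1 \text{ and } y_p = 0, \\
-1 & \text{if } \chi_p = 1 \text{ and } y_p \neq 0.
\end{cases}
\end{equation}

The non-trivial alternating pairing $V \times V \to \mu_2$ makes $V_\chi$ self-dual. Write $\langle \cdot, \cdot \rangle_v$ for the local Tate pairing. For a function $w_v$ on $H^1(\Q_v, V_\chi)$ put
\[
\widehat{w}_v(y) = \frac{1}{|H^0(\Q_v, V_\chi)|} \sum_x w_v(x) \langle x, y \rangle_v.
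\]
At an odd prime, the indicator function of the unramified classes is its own transform. We use the following standard form of Poisson summation (compare \cite{FLN, AO}).

\begin{lemma}
\label{lem:poisson}
If $w_v$ is the indicator function of the unramified classes for almost all $v$, then
\[
\sum_{x \in H^1(\Q, V_\chi)} \prod_v w_v(x_v) = \sum_{y \in H^1(\Q, V_\chi)} \prod_v \widehat{w}_v(y_v).
\]
\end{lemma}

\begin{proof}
Let $T$ be a large finite set of places and let $W = \prod_{v \in T} H^1(\Q_v, V_\chi)$. By Poitou--Tate duality \cite[(8.6.10)]{NSW}, the image in $W$ of the classes unramified outside $T$ is its own annihilator. The ratio $|H^1(\Q_v, V_\chi)|/|H^0(\Q_v, V_\chi)|^2$ is $4$ for $v = 2$, is $1/4$ for $v = \infty$, and is $1$ otherwise. So $|W|^{1/2} = \prod_{v \in T} |H^0(\Q_v, V_\chi)|$, and the lemma is Poisson summation on the finite group $W$.
\end{proof}

\section{Criterion for weak approximation}
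\label{sec:crit}
The next result is due to Tate in degree $12$, to Kunyavski\u{\i} \cite{Kun} in degree $4$, and to Drakokhrust--Platonov \cite{DP} in degree $6$. The passage to weak approximation is by the exact sequence of Voskresenski\u{\i}. See also \cite{HKY, MN}.

\begin{theorem}
\label{thm:crit}
For a tetrahedral field $K$ the following are equivalent:
\begin{itemize}
\item $T_K$ satisfies weak approximation;
\item $K$ fails the Hasse norm principle;
\item every decomposition group of the normal closure of $K$ is cyclic.
\end{itemize}
\end{theorem}

Let $S$ be a finite set of places containing $\infty$, $2$ and $3$. For $x \in H^1(\Q, V_\chi)$, let $n_S(x)$ be the product of the primes outside $S$ at which $x$ is ramified. For $r \mid n_S(x)$ put $e(r; x) = \prod_{p \mid r} e_p(x_p)$. These signs satisfy one global relation.

\begin{lemma}
\label{lem:rec}
There is a sign $\sigma$, depending only on $(\chi_v, x_v)_{v \in S}$, such that
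\[
e(n_S(x); x) = \sigma \chi_{-4}(n_S(x)).
\]
\end{lemma}

\begin{proof}
Pull back the central extension $\mathrm{SL}_2(\mathbb{F}_3) \to A_4$ to a class in $\mathrm{Br}(\Q)[2]$. Its local invariants, viewed as signs, have product $1$. At a prime $p \notin S$ not dividing $n_S(x)$, the local homomorphism is unramified or has image of order $3$, so it lifts.

Let $p \mid n_S(x)$. The preimage of $V$ is the quaternion group. Let $i$ and $u$ be lifts of the images of tame inertia and Frobenius. Then $i$ has order $4$ and $uiu^{-1} = i^{e_p(x_p)}$, whatever the choice of lifts. The local homomorphism lifts if and only if $uiu^{-1} = i^p$. Hence the invariant at $p$ is $e_p(x_p)\chi_{-4}(p)$. We take $\sigma$ to be the product of the invariants at the places in $S$.
\end{proof}

\section{Analytic tools}
\subsection{Points on conics}
The following uniform bound is due to Browning and Heath-Brown (see \cite{BHB}). We include the short proof.

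\begin{lemma}
\label{lem:conic}
Let $q$ be a non-singular rational ternary quadratic form. Let $\Lambda \subseteq \Z^3$ be a lattice of finite index, let $B \subset \mathbb{R}^3$ be a symmetric convex body, and put $u = \mathrm{vol}(B)/[\Z^3 : \Lambda]$. Then $O(1 + u^{1/3})$ points of the projective conic $q = 0$ have a non-zero representative in $\Lambda \cap B$. The implied constant is absolute.
\end{lemma}

\begin{proof}
If $u < 1$, then $\Lambda \cap B$ lies in a plane through the origin, and there are at most two points. Otherwise scale $q$ to be integral and primitive on $\Lambda$, and pick a prime $\ell$ with $2u^{1/3} < \ell \leq 4u^{1/3}$. We represent points by primitive vectors of $\Lambda$.

There are at most $2\ell + 1$ non-singular points modulo $\ell$. Lift one of them to an $\ell$-adic zero $x_0$. The zeros reducing to it lie in $\Z_\ell x_0 + \ell\{y : \nabla q(x_0) \cdot y \equiv 0 \bmod \ell\}$. This lattice has index $\ell^3 > u$, so it contributes at most two points. The zeros with singular reduction lie in a single sublattice of index at least $\ell \geq 3$. Repeating the argument for that sublattice and summing a geometric series gives the result.
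\end{proof}

\subsection{Sums of multiplicative functions}
\begin{lemma}
\label{lem:SD}
Let $w \in [0, 1]$, let $\lambda \in \{1, \chi_{-4}\}$ and let $s$ be a positive multiple of $6$. Put $b(p) = 1 + \chi_{-3}(p) + w\lambda(p)$ for $p \nmid s$ and $b(p) = 0$ for $p \mid s$. Put $\nu = 1 + w$ if $\lambda = 1$ and $\nu = 1$ otherwise. Then for $Y \geq 3$
\[
\sum_{k \leq Y} \mu^2(k) \prod_{p \mid k} b(p) = \frac{Y(\log Y)^{\nu - 1}}{\Gamma(\nu)} \prod_p \left(1 + \frac{b(p)}{p}\right)\left(1 - \frac{1}{p}\right)^{\nu} + O\left(s^\epsilon Y (\log Y)^{\nu - 2}\right).
\]
\end{lemma}

\begin{proof}
The Dirichlet series is $\zeta(z) L(z, \chi_{-3}) L(z, \lambda)^w$ times a function that is holomorphic and $O(s^\epsilon)$ for $\mathrm{Re}(z) \geq 3/4$. Now apply the Selberg--Delange method \cite[Chapter II.5]{Ten}.
\end{proof}

For the rest of this section fix $\eta \in (0, 1)$ and $B \geq 1$, on which implied constants may depend. Let $Y$ be large and put
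\begin{equation}
\label{eq:params}
L = \log Y, \qquad Z = \exp(L^\eta), \qquad Z_0 = \exp(L^{\eta/2}).
\end{equation}

\begin{lemma}
\label{lem:integers}
Suppose that $|b(p)| \leq 3$ for all $p$, and that $\sum_{p \leq x} b(p) \ll xL^{-B}$ for $Z_0 \leq x \leq Y$. Then for $Z \leq x \leq Y$ and $1 \leq m \leq Y^2$
\[
\sum_{\substack{l \leq x \\ \gcd(l, m) = 1}} \mu^2(l) \prod_{p \mid l} b(p) \ll xL^{3 - B}.
\]
\end{lemma}

\begin{proof}
By Rankin's trick, the $l$ with no prime factor above $Z_0$ contribute $O(x^{1 - 1/\log Z_0} L^9)$, which is acceptable. Write any other $l$ as $pl'$, where $p > Z_0$ is its largest prime factor. For fixed $l'$, the prime $p$ runs through a subinterval of $(Z_0, x/l']$, from which $O(L)$ divisors of $m$ are omitted. So the sum over $p$ is $O(xL^{-B}/l')$. Finally, $\sum_{l' \leq Y} 3^{\omega(l')}/l' \ll L^3$.
\end{proof}

\subsection{A large sieve}
Let $\mathcal{R}$ be the set of isomorphism classes of the representations $\lambda\chi$ and $\lambda \otimes \varrho_y$, where $\lambda \in \{1, \chi_{-4}\}$, where $\chi$ is a cubic character, and where $y \neq 0$. All of them are irreducible, non-trivial and monomial. For $\varrho \in \mathcal{R}$, let $q(\varrho)$ be the product of the ramified primes. Let $a_\varrho(p)$ be the trace of Frobenius if $p \nmid q(\varrho)$ and $0$ otherwise. We call $\varrho$ \emph{exceptional} if
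\[
\Big|\sum_{p \leq x} a_\varrho(p)\Big| > xL^{-B} \quad \text{for some } x \in [Z_0, Y].
\]

\begin{proposition}
\label{prop:exc}
The sum of $q(\varrho)^{-1/2}$ over the exceptional $\varrho \in \mathcal{R}$ with $q(\varrho) \leq Y^2$ is $O(L^{-B})$.
\end{proposition}

\begin{proof}
The field cut out by $\varrho$ is Galois of degree at most $24$ and has discriminant $O(q(\varrho)^{O(1)})$. Its only possible quadratic subfield is $\Q(i)$. A simple real zero of the zeta function of a Galois field comes from a subfield of degree at most $2$ \cite[Theorem 3]{Stark}, so there is no Siegel zero. The effective Chebotarev theorem \cite{LO} now shows that, for any fixed $D$ and large $Y$, no $\varrho$ with $q(\varrho) \leq L^D$ is exceptional. It therefore suffices to prove that
\begin{equation}
\label{eq:exccount}
\#\{\varrho \text{ exceptional} : q(\varrho) \leq Q\} \ll Q^{1/4} L^{O(1)} \qquad (2 \leq Q \leq Y^2),
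\end{equation}
then to sum dyadically and take $D$ large.

We follow the method of \cite{DK}. Redefine $a_\varrho(p)$ to be $0$ for $p < 100$, and extend $a_\varrho$ completely multiplicatively. Let $\varrho \neq \varrho'$ satisfy $q(\varrho), q(\varrho') \leq Q$. By Mackey's formula, $\varrho \otimes \overline{\varrho'}$ is a sum of monomial representations, and it has no trivial constituent. So $L(z, \varrho \otimes \overline{\varrho'})$ is a product of entire Hecke $L$-functions of bounded degree and conductor $Q^{O(1)}$. The series $\sum_n a_\varrho(n)\overline{a_{\varrho'}(n)} n^{-z}$ equals this $L$-function times a factor that is holomorphic and $O(Q)$ for $\mathrm{Re}(z) \geq 3/4$. The convexity bound gives
\[
\sum_n a_\varrho(n) \overline{a_{\varrho'}(n)} e^{-n/N} \ll N^{3/4} Q^{O(1)}.
\]
For $\varrho = \varrho'$ the sum is trivially $O(N(\log N)^8)$. There are $Q^{O(1)}$ representations in all, by \eqref{eq:crude} and Minkowski's bound for the class number. By duality there is an absolute constant $c_1$ such that, for $N \geq Q^{c_1}$ and any complex numbers $b_n$,
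\[
\sum_{q(\varrho) \leq Q} \Big|\sum_{n \leq N} b_n a_\varrho(n)\Big|^2 \ll N (\log N)^8 \sum_{n \leq N} |b_n|^2.
\]

Fix $x \in [Z_0, Y]$ and let $k \geq 1$ be minimal with $x^k \geq Q^{c_1}$. We apply the inequality to $(\sum_{p \leq x} a_\varrho(p))^k$, for which $N = x^k$ and $\sum |b_n|^2 \leq k!\, x^k$. The number of $\varrho$ with $|\sum_{p \leq x} a_\varrho(p)| > xL^{-B}/2$ is then
\[
\ll L^8 k!\, (2L^B)^{2k} \leq L^{O(k)} \ll Q^{1/4} L^{O(1)},
\]
because $k \leq 1 + c_1 \log Q/\log Z_0$. An exceptional $\varrho$ satisfies this inequality at one of $O(L^{B + 1})$ values of $x$ in a geometric progression of ratio $1 + L^{-B}/100$. This proves \eqref{eq:exccount}.
\end{proof}

\section{Cyclic cubic fields}
\label{sec:torsion}
The aim of this section is to control the factor $h(\chi)$ in \eqref{eq:crude}.

\begin{theorem}
\label{thm:torsion}
The sum of $h(F)$ over the cyclic cubic fields $F$ of conductor at most $Y$ is $O(Y)$.
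\end{theorem}

Let $\zeta_3$ be a primitive cube root of unity. For $g = (a, \beta) \in \Z \oplus \Z[\zeta_3] \cong \Z^3$ put
\[
R(g) = a^2 - N\beta, \qquad \Delta(g) = a^2 - 4N\beta,
\]
and define an integral binary quadratic form in $J \in \Z[\zeta_3]$ by
\[
Q_g(J) = \Tr(\beta^3 J^2) + (a^3 - 3aN\beta) NJ.
\]
Its discriminant is $-3\left((a^3 - 3aN\beta)^2 - 4(N\beta)^3\right) = -3R^2\Delta$. The coefficients of $Q_g$ are cubic forms in $g$ with no common non-trivial zero in characteristic other than $2$ and $3$. So for primitive $g$, the content of $Q_g$ divides a fixed power of $6$.

\subsection{Reduction to conics}
Let $F$ have conductor $c$. Choose one of its two cubic characters and let $\tau$ be the Gauss sum. Then $\tau\overline{\tau} = c$, and $J = \tau^2/\overline{\tau}$ is a Jacobi sum. In particular $J \in \Z[\zeta_3]$ and $NJ = c$. Since $F(\zeta_3) = \Q(\zeta_3, \tau)$ and $\tau^3 = cJ$, the element $J$ determines $F$. The only rational prime that can divide $J$ is $3$.

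Put $\theta = \tau/\overline{\tau}$, so that $|\theta| = 1$ and $\theta^3 = J^2/c$. The conjugates of $\theta$ over $\Q(\zeta_3)$ are the numbers $\zeta_3^i\theta$. Every element of $F$ is uniquely of the form
\[
\gamma_g = a + \beta\theta + \overline{\beta}\,\overline{\theta}, \qquad g = (a, \beta) \in \Q \oplus \Q(\zeta_3),
\]
and the characteristic polynomial of $\gamma_g$ is
\begin{equation}
\label{eq:charpoly}
T^3 - 3aT^2 + 3R(g)T - Q_g(J)/c.
\end{equation}

\begin{lemma}
\label{lem:rep}
Every non-trivial totally positive class in $\Sel(F)$ is represented by $ck\gamma_g$, where $k \geq 1$ is squarefree, $g \in \Z^3$ is primitive, $|g| \ll c^{1/3}/k$ and $R(g)\Delta(g) \neq 0$. Moreover
\begin{equation}
\label{eq:conic}
Q_g(J) = km^2
\end{equation}
for some integer $m \ll c/k^2$.
\end{lemma}

\begin{proof}
Let $\delta$ represent the class and write $(\delta) = I^2$. Let $\mathfrak{c}$ be the ideal of $F$ with $\mathfrak{c}^3 = (c)$. It has norm $c$, and $\mathfrak{c}^2$ is the different. The lattice $\sqrt{\delta}\, I^{-1}\mathfrak{c} \subset F \otimes \mathbb{R}$ has covolume $c^2$. By Minkowski's theorem there is a non-zero $x \in I^{-1}\mathfrak{c}$ such that all conjugates of $\gamma = 9\delta x^2/c$ lie in $(0, 9c^{1/3}]$. Note that $\gamma \in 9\mathfrak{c}^{-1}$.

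The coordinates of $\gamma$ are $\frac{1}{3}\Tr(\gamma)$ and $\frac{1}{3}\Tr_{F(\zeta_3)/\Q(\zeta_3)}(\gamma\overline{\theta})$, and they are $O(c^{1/3})$. The first is clearly an integer. Since $c\overline{\theta}^3$ is integral, we have
\[
\gamma\overline{\theta} \in 9\mathfrak{c}^{-2}O_{F(\zeta_3)} \subseteq 9(\sqrt{-3})^{-1}\mathfrak{c}^{-2}O_F[\zeta_3],
\]
so the second coordinate is integral too. After dividing $\gamma$ by the square of an integer, we have $\gamma = k\gamma_g$ with $k$ squarefree and $g$ primitive. The norm of $ck\gamma_g$ is $c^2k^3Q_g(J)$, and it is a square. This gives \eqref{eq:conic}, and the bound for $m$ follows from $Q_g(J) \ll |g|^3 c$.

As $\gamma_g$ is totally positive, \eqref{eq:charpoly} shows that $a > 0$ and $R(g) > 0$. Suppose that $\Delta(g) = 0$. By Hilbert's Theorem 90 we have $2\beta/a = \xi/\overline{\xi}$ for some $\xi \in \Q(\zeta_3)$, and then
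\[
\gamma_g = \frac{a}{2cN\xi}\left(\xi\tau + \overline{\xi}\overline{\tau}\right)^2.
\]
So the class is represented by a rational number. A rational number with square norm from $F$ is a square, contrary to the non-triviality of the class.
\end{proof}

\subsection{Lattices}
Fix a squarefree $k \geq 1$. Let $g$ be primitive with $R\Delta \neq 0$. If $p \geq 5$ divides $R\Delta$, then $Q_g$ has rank one modulo $p$, so its non-zero values have a common Legendre symbol $\psi_p(g)$. Since $Q_g$ is cubic in $g$, we have
\begin{equation}
\label{eq:scale}
\psi_p(ug) = \left(\frac{u}{p}\right)\psi_p(g) \qquad (u \in \Z_p^\times).
\end{equation}
Define $\rho(g) = \prod_{p \mid R\Delta} \rho_p(g)$, where
\[
\rho_p(g) =
\begin{cases}
1 + \left(\frac{k}{p}\right)\psi_p(g) & \text{if } p \nmid 6k \text{ and } v_p(R\Delta) = 1, \\
2v_p(R\Delta) + 2 & \text{otherwise.}
\end{cases}
\]
The next lemma refines the lattice method of Heath-Brown \cite{HB}. It uses that the valuations of our classes are even, and not only that their norms are squares. This saves a logarithm.

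\begin{lemma}
\label{lem:lattices}
For fixed $k$ and $g$, the vectors $(J, m) \in \Z^3$ that arise in Lemma \ref{lem:rep} lie in a union of $O(\rho(g))$ lattices, each of index $\gg R^2|\Delta|$.
\end{lemma}

\begin{proof}
We work at each prime $p \mid R\Delta$ and intersect the resulting lattices. Put $v = v_p(R^2\Delta)$.

Suppose first that $p \geq 5$. There are coordinates $(z, z')$ on $\Z_p \otimes \Z[\zeta_3]$ in which $Q_g = uz^2 + u'p^vz'^2$ with $u$ and $u'$ units. Thus $uz^2 \equiv km^2 \bmod p^v$, and there are two cases.
\begin{enumerate}
\item[(a)] We have $v_p(km^2) \geq v$. Then $p^{\lceil v/2 \rceil} \mid z$ and $p^{\lfloor v/2 \rfloor} \mid m$.
\item[(b)] We have $v_p(km^2) < v$. Then $k/u$ is the square of a unit and $v_p(z) = v_p(m) = j$ for some $j < v/2$. Hence $p^j \mid m$ and $z \equiv \pm\sqrt{k/u}\, m \bmod p^{v - j}$.
\end{enumerate}
Together these give at most $v + 2 \leq 2v_p(R\Delta) + 2$ lattices of index $p^v$.

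For $p \in \{2, 3\}$ the content of $Q_g$ is bounded. Completing the square gives a congruence $z^2 \equiv u''m^2 \bmod p^{v - O(1)}$ in which $u''$ has bounded valuation. The same two cases then give $O(v + 1)$ lattices of index $\gg p^v$.

It remains to exclude (a) when $p \nmid 6k$ and $v_p(R\Delta) = 1$, for then (b) has $j = 0$ and gives $\rho_p(g)$ lattices. In case (a) we have $p \mid z$ and $p \mid m$.

If $p \mid \Delta$, then $v = 1$ and \eqref{eq:conic} forces $p \mid z'$. So $p \mid J$, which is impossible.

Now let $p \mid R$. The polynomial \eqref{eq:charpoly} has constant term $-km^2/c$, so it is $p$-integral and congruent to $T^2(T - 3a)$. If $p \mid c$, then $p$ is totally ramified in $F$, so all three roots are congruent and $p \mid a$. This gives $p \mid \Delta$, a contradiction. If $p \nmid c$, then two conjugates of $\gamma_g$ have positive valuation at a given prime above $p$. These valuations are even, because $ck\gamma_g$ represents a class in $\Sel(F)$. As $p$ is unramified, $p^2$ divides the second elementary symmetric function $3R$ of the conjugates. This is again a contradiction.
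\end{proof}

\subsection{The average number of lattices}
\begin{lemma}
\label{lem:sieve}
Let $\mathcal{B}$ be a cube of side $U^{1/2} \geq 1$ on which $|g| \ll U$. The sum of $\rho(g)$ over the primitive $g \in \mathcal{B}$ with $R\Delta \neq 0$ is $O(k^\epsilon U^{3/2})$.
\end{lemma}

\begin{proof}
We use the method of Erd\H{o}s and Shiu \cite{Shiu}. We may assume that $U$ is large.

Let $\delta(p^j)$ be the measure of the set of $g \in \Z_p^3 - p\Z_p^3$ with $p^j \mid R\Delta$. The forms $R$ and $\Delta$ are non-singular, and for $p \geq 5$ they both vanish modulo $p$ only if $p \mid a$ and $p \mid N\beta$. Hence
\[
\delta(p) = 2/p + O(p^{-2}), \qquad \delta(p^j) \ll p^{-\max(2, j/2)} \quad (j \geq 2).
\]
Let $E(p^j)$ be the integral of $\rho_p$ over the set of such $g$ with $v_p(R\Delta) = j$, and extend $E$ multiplicatively. Then $E(p^j) \ll j\delta(p^j)$. By \eqref{eq:scale} the symbol $\psi_p$ has mean zero, so $E(p) = 2/p + O(p^{-2})$ for $p \nmid 6k$.

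Put $D = U^{1/20}$. Let $A$ be a large absolute constant and let $p_0 = e^{10A}$. Discard the $g$ for which $p^j \mid R\Delta$ for some $j \geq 2$ with $D^{1/(2p_0)} < p^j \leq D$. They form a proportion $O(D^{-1/(20p_0)})$ of the cube. Since $\rho(g) \ll U^\epsilon$, their contribution is negligible.

For the remaining $g$, list the prime powers exactly dividing $R\Delta$ in increasing order of the prime. Let $d$ be the longest initial product that is at most $D$, and let $p$ be the next prime, with $p = \infty$ if there is none. Put $i = 1$ if $p > D^{1/2}$. Otherwise define $i \geq 2$ by $D^{1/(i + 1)} < p \leq D^{1/i}$. In all cases the prime factors of $d$ are at most $D^{1/i}$, and those of $R\Delta/d$ exceed $D^{1/(i + 1)}$. The latter primes therefore contribute a factor at most $c_2^i$ to $\rho(g)$, where $c_2$ is independent of $A$.

If $i \geq 2$, then the power of $p$ in $R\Delta$ is at most $D^{1/2}$, by what we discarded. So $d > D^{1/2}$. For the same reason this forces $p > p_0$, and hence $Ai/\log D \leq 1/10$.

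Fix $i$ and $d$. We split $g$ into classes modulo $d\prod_{\ell \mid d}\ell \leq D^2$. In each class we apply a two-dimensional upper bound sieve with the primes up to $D^{1/(i + 1)}$ that do not divide $d$. The total contribution of a given $i$ is then
\[
\ll c_2^i\, U^{3/2} \left(\frac{i}{\log D}\right)^2 \sum_d E(d) \left(\frac{d}{\varphi(d)}\right)^2.
\]
For $i = 1$ the sum over $d$ is $O(k^\epsilon (\log D)^2)$. For $i \geq 2$ we insert the factor $(d/D^{1/2})^{Ai/\log D} \geq 1$ and bound the sum by
\[
\ll e^{-Ai/2} k^\epsilon \prod_{\ell \leq D^{1/i}} \left(1 + 2\ell^{Ai/\log D - 1} + O(\ell^{-3/2})\right) \ll_A e^{-Ai/2} k^\epsilon \left(\frac{\log D}{i}\right)^2,
\]
where $\ell$ runs over primes. Taking $e^{A/2} > 2c_2$ and summing over $i$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
There are $O(Y)$ fields, since $J$ determines $F$. The totally positive classes have index at most $4$ in $\Sel(F)$. So it suffices to count the triples $(k, g, J)$ that arise in Lemma \ref{lem:rep} with $c \leq Y$.

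Fix $k$ and $g$. The vector $(J, m)$ lies in a box of volume $O(Y^2/k^2)$, and its class in $\mathbb{P}^2(\Q)$ determines it up to $O(1)$ choices. Also $R^2|\Delta| \ll Y^2/k^2$. By Lemmas \ref{lem:conic} and \ref{lem:lattices}, the number of $J$ is
\[
\ll \rho(g) \left(\frac{Y^2}{k^2R^2|\Delta|}\right)^{1/3}.
\]

We sum this over dyadic ranges $|g| \asymp U$ and $\min(|R|, |\Delta|) \asymp U^2/W$, where $1 \leq U \ll Y^{1/3}/k$ and $1 \leq W \ll U^2$. The real cones $R = 0$ and $\Delta = 0$ meet only at the origin. Hence $\max(|R|, |\Delta|) \gg U^2$, and so $R^2|\Delta| \gg U^6/W^2$.

Such a range lies within distance $O(U/W)$ of the two cones. If $W \leq U^{1/2}$, it is covered by $O(U^{3/2}/W)$ cubes of side $U^{1/2}$, and Lemma \ref{lem:sieve} gives $\sum \rho(g) \ll k^\epsilon U^3/W$. For any $W$ we have $\sum \rho(g) \ll U^{3 + \epsilon}/W$, because $a$ and the value of $R$ or $\Delta$ determine $\beta$ up to $O(U^\epsilon)$ choices. Thus the sum over $W$ of $W^{2/3}\sum\rho(g)$ is $O(k^\epsilon U^3)$. The number of triples is therefore
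\[
\ll \sum_k \sum_{U} Y^{2/3} k^{-2/3 + \epsilon} U \ll Y \sum_k k^{-5/3 + \epsilon} \ll Y. \qedhere
\]
\end{proof}

\section{The character sum}
\label{sec:charsum}
Let $S$ be a finite set of places containing $\infty$, $2$ and $3$, and let $s$ be the product of its primes. For $v \in S$ let $\Sigma_v \subseteq \Hom(G_v, A_4)$ be non-empty and stable under conjugation. We assume that $\Sigma_p \subseteq \Hom(G_p, V)$ for every $p \geq 5$ in $S$.

For $\phi \in \Epi(G_\Q, A_4)$, let $f(\phi)$ and $n_S(\phi)$ be the products of the primes outside $S$ with inertia of order $3$ and $2$ respectively. Let $j_S(\phi)$ be the number of primes outside $S$ with non-cyclic decomposition group. For $\kappa \geq 1$ and $t \in [0, 1]$ put
\[
N_\kappa(Y; \Sigma, t) = \sum_{\substack{\phi \in \Epi(G_\Q, A_4) \\ \phi_v \in \Sigma_v \ \forall v \in S \\ f(\phi)^\kappa n_S(\phi) \leq Y}} t^{j_S(\phi)}.
\]
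This section and the next prove the following result.

\begin{theorem}
\label{thm:technical}
\textup{(i)} Fix $A \geq 2$ and put $\nu = (3 + t)/2$. Uniformly for $s \leq (\log Y)^A$, we have
\[
N_1(Y; \Sigma, t) = \frac{12\, C_S}{\Gamma(\nu)} \prod_{v \in S} \frac{|\Sigma_v|}{12} \cdot Y(\log Y)^{\nu - 1} + O_{A, \epsilon}\left(Y(\log Y)^\epsilon\right),
\]
where
\[
C_S = \prod_{p \in S}\left(1 - \frac{1}{p}\right)^{\nu} \prod_{p \notin S}\left(1 + \frac{\nu + \chi_{-3}(p)}{p}\right)\left(1 - \frac{1}{p}\right)^{\nu}.
\]

\textup{(ii)} Let $\kappa > 1$ and $S = \{\infty, 2, 3\}$. Then $N_\kappa(Y; \Sigma, 0)$ is asymptotic to a positive constant times $Y(\log Y)^{-1/2}$.
\end{theorem}

We use the parameters \eqref{eq:params}, with $\eta$ small and $B$ large in terms of $A$. Since $s \leq L^A$, any quantity of size $O(1)^{|S|}$ is $L^{o(1)}$. We may therefore fix the local pairs $(\chi_v, x_v)_{v \in S}$, and sum over them at the end. From now on $\chi$ runs over the non-trivial cubic characters with these local components. Its conductor is $f$ or $9f$, where $f = f(\chi)$ is coprime to $s$.

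Let $N(Y)$ be the sum of $t^{j_S}$ over the pairs $(\chi, x)$ with the given local components and with $f^\kappa n_S(x) \leq Y$. We allow $x = 0$, at a cost of $O(Y^{1/\kappa})$. Put $w_\pm = (1 \pm t)/2$. Then
\[
t^{j_S} = \prod_{p \mid n_S(x)} \left(w_+ + w_- e_p(x_p)\right) = \sum_{n_1n_2 = n_S(x)} w_+^{\omega(n_1)} w_-^{\omega(n_2)} e(n_2; x).
\]
When $n_2 > n_1$, we use Lemma \ref{lem:rec} to replace $e(n_2; x)$ by $\sigma\chi_{-4}(n_1n_2)e(n_1; x)$. For coprime squarefree integers $l$ and $r$, both coprime to $sf$, define
\[
T_\chi(l, r) = \sum_{x\,:\,n_S(x) = lr} e(r; x),
\]
where $x$ has the given components in $S$. We obtain
\begin{equation}
\label{eq:NY}
\begin{split}
N(Y) = {} & \sum_\chi \sum_{\substack{l \geq r \\ f^\kappa lr \leq Y}} w_+^{\omega(l)} w_-^{\omega(r)} T_\chi(l, r) \\
& + \sigma \sum_\chi \sum_{\substack{l > r \\ f^\kappa lr \leq Y}} w_-^{\omega(l)} w_+^{\omega(r)} \chi_{-4}(lr) T_\chi(l, r).
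\end{split}
\end{equation}

\begin{lemma}
\label{lem:dual}
We have
\[
T_\chi(l, r) = \sum_{\substack{y \in H^1(\Q, V_\chi) \\ n_S(y) = r}} c(y) \prod_{p \mid l} a_y(p),
\]
where $c(y)$ is independent of $l$ and satisfies $|c(y)| \leq 3^{\omega(r)}$. Moreover
\[
c(0) = \prod_{v \in S} |H^0(\Q_v, V_\chi)|^{-1}.
\]
\end{lemma}

\begin{proof}
Both sides vanish unless $\chi_p = 1$ for all $p \mid lr$. In that case we apply Lemma \ref{lem:poisson}.

At $v \in S$ the weight is the indicator function of $x_v$. Its transform is $\langle x_v, y_v \rangle_v/|H^0(\Q_v, V_\chi)|$.

At $p \mid l$ the weight is $1 - \mathbf{1}_{\mathrm{unr}}$, with transform $4 \cdot \mathbf{1}_{\{0\}} - \mathbf{1}_{\mathrm{unr}}$. This vanishes on ramified classes, and by \eqref{eq:trace} it equals $a_y(p)$ on unramified ones.

At $p \mid r$ the weight is $e_p$ on the twelve ramified classes and zero elsewhere, so its transform is bounded by $3$. If $y_p$ is unramified, then $\langle x_p, y_p \rangle_p$ depends only on the restriction of $x_p$ to inertia. The signs $e_p$ sum to zero over the classes with a given restriction, so the transform vanishes at $y_p$.
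\end{proof}

We insert Lemma \ref{lem:dual} into \eqref{eq:NY} and write $N(Y) = N_{\text{main}}(Y) + N_{\text{osc}}(Y)$, where $N_{\text{main}}(Y)$ is the contribution of $y = 0$.

\section{Oscillation of characters and the main term}
\label{sec:osc}
\subsection{Small variables}
Consider the terms of $N_{\text{osc}}(Y)$ with $l \leq Z$. For these also $r \leq Z$. By \eqref{eq:crude} and Theorem \ref{thm:torsion} they contribute
\[
\ll 4^{|S|} \sum_{l, r \leq Z} 3^{\omega(l)} 12^{\omega(r)} \sum_{f(\chi)^\kappa \leq Y/(lr)} h(\chi) \ll 4^{|S|} \sum_{l, r \leq Z} 3^{\omega(l)} 12^{\omega(r)} \left(\frac{Y}{lr}\right)^{1/\kappa}.
\]
This is $O(YL^{16\eta})$ if $\kappa = 1$, and $Y^{1/\kappa + o(1)}$ if $\kappa > 1$.

\subsection{Large variables}
Fix $\chi$ and $y \neq 0$, and put $r = n_S(y)$. In each of the two sums in \eqref{eq:NY}, the terms with $l > Z$ give a factor of size at most $3^{\omega(r)}$ times
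\begin{equation}
\label{eq:inner}
\sum_{\substack{\max(Z, r) < l \leq Y/(f^\kappa r) \\ \gcd(l, sfr) = 1}} \mu^2(l) \prod_{p \mid l} w\, a_\varrho(p).
\end{equation}
Here $\varrho = \lambda \otimes \varrho_y$, and $(w, \lambda)$ is $(w_+, 1)$ or $(w_-, \chi_{-4})$.

If $\varrho$ is not exceptional, then \eqref{eq:inner} is $O(YL^{3 - B}/(fr))$ by Lemma \ref{lem:integers}. By \eqref{eq:crude} and Theorem \ref{thm:torsion}, these terms contribute
\[
\ll 4^{|S|} YL^{3 - B} \sum_{f(\chi) \leq Y} \frac{h(\chi)}{f(\chi)} \sum_{r \leq Y} \frac{12^{\omega(r)}}{r} \ll YL^{17 - B}.
\]

If $\varrho$ is exceptional, we bound \eqref{eq:inner} trivially by $O(YL^2/(fr))$. For given $\lambda$, each $\varrho$ comes from at most six pairs $(\chi, y)$. Since $q(\varrho) \leq sfr \leq Y^2$, we have $3^{\omega(r)}/(fr) \ll s^{1/2}q(\varrho)^{-1/2}$. By Proposition \ref{prop:exc}, these terms contribute $O(YL^{2 + A/2 - B})$.

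Altogether
\begin{equation}
\label{eq:osc}
N_{\text{osc}}(Y) \ll
\begin{cases}
YL^{16\eta} & \text{if } \kappa = 1, \\
YL^{-1} & \text{if } \kappa > 1.
\end{cases}
\end{equation}

\subsection{The main term}
For $y = 0$ we have $r = 1$ and $a_0(p) = 1 + \chi(p) + \overline{\chi}(p)$. Thus
\begin{equation}
\label{eq:main}
N_{\text{main}}(Y) = c(0)\left(M(w_+, 1) + \sigma M(w_-, \chi_{-4})\right) + O(Y^{1/\kappa}),
\end{equation}
where
\[
M(w, \lambda) = \sum_\chi \sum_{\substack{l \leq Y/f^\kappa \\ \gcd(l, sf) = 1}} \mu^2(l) \lambda(l) w^{\omega(l)} \prod_{p \mid l} \left(1 + \chi(p) + \overline{\chi}(p)\right).
\]

\subsection*{Case I: $\kappa = 1$}
We expand the last product as $\sum_{am = l} \prod_{p \mid m} (\chi(p) + \overline{\chi}(p))$.

First consider the terms with $m > Z$. If $\lambda\chi$ is not exceptional, we apply Lemma \ref{lem:integers} to the sum over $m$. Summing over $a$ and $\chi$ then gives $O(YL^{5 - B})$. If $\lambda\chi$ is exceptional, we use the trivial bound $O(YL^2/f)$ and Proposition \ref{prop:exc}. So these terms contribute $O(Y)$.

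Now let $m \leq Z$. Write $\chi = \chi'\chi_0$. Here $\chi'$ is a character modulo $9$ determined by the local data, and $\chi_0$ is primitive of conductor $f$ with $\chi_0^3 = 1$. The remaining local conditions prescribe $\chi_0(p)$ for each $p \mid s$. We may include $\chi = 1$ if it satisfies them, at a cost of $O(YL^{2\eta})$.

By orthogonality, the indicator function of the local conditions is the average of $\chi_0(u)$ over the $3^{\omega(s)}$ divisors $u$ of $s^2$, each multiplied by a root of unity. This root of unity is $1$ for $u = 1$. We also have
\[
\prod_{p \mid m} \left(\chi(p) + \overline{\chi}(p)\right) = \sum_{m_1m_2 = m} \chi(m_1m_2^2).
\]
So we are led to the sums
\[
U(k) = \sum_{\substack{\chi_0\,:\,f \leq T \\ \gcd(f, sam) = 1}} \chi_0(k), \qquad T = \frac{Y}{am}, \quad k = um_1m_2^2 \leq Z^3.
\]

If $k > 1$, then $k$ is not a cube. Each prime $p \equiv 1 \bmod 3$ carries two cubic characters, namely the cubic residue symbols modulo the two primes of $\Z[\zeta_3]$ above $p$. Hence the Dirichlet series attached to $U(k)$ is the product of two factors. One is the $L$-function over $\Q(\zeta_3)$ of the non-trivial Hecke character $(k/\cdot)_3$, whose conductor has norm $O(k^2)$. The other is holomorphic and $O(\prod_{p \mid sam}(1 + p^{-3/4})^2)$ for $\mathrm{Re}(z) \geq 3/4$. Perron's formula and the convexity bound give
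\[
U(k) \ll kT^{9/10} \prod_{p \mid sam} \left(1 + p^{-3/4}\right)^2.
\]
The terms with $k > 1$ and $T > Z^{50}$ therefore contribute $O(Y/Z)$. For $T \leq Z^{50}$ we use the trivial bound $U(k) \ll T$, which gives
\[
\ll \sum_{m \leq Z} 2^{\omega(m)} \sum_{Y/(mZ^{50}) \leq a \leq Y/m} \frac{Y}{am} \ll YL^{3\eta}.
\]

What remains is the term $k = 1$, that is, $u = m = 1$. It equals
\[
3^{-\omega(s)} \sum_{\substack{fa \leq Y \\ \gcd(fa, s) = 1}} \mu^2(fa) \lambda(a) w^{\omega(a)} \prod_{p \mid f} \left(1 + \chi_{-3}(p)\right),
\]
and Lemma \ref{lem:SD} evaluates it. We find that $M(w_-, \chi_{-4}) \ll YL^{3\eta}$ and that
\[
M(w_+, 1) = \frac{3^{-\omega(s)} C_S}{\Gamma(\nu)} YL^{\nu - 1} + O(YL^{3\eta}).
\]

We combine this with \eqref{eq:osc} and \eqref{eq:main}, and sum over the local pairs belonging to $\Sigma$. By Section \ref{sec:par}, the sum of $c(0)$ over these pairs is $\prod_{v \in S} |\Sigma_v|/4$, and each global pair with $x \neq 0$ gives four epimorphisms. Since $\omega(s) = |S| - 1$, we have
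\[
4 \cdot 3^{-\omega(s)} \prod_{v \in S} \frac{|\Sigma_v|}{4} = 12 \prod_{v \in S} \frac{|\Sigma_v|}{12}.
\]
Taking $\eta$ small in terms of $\epsilon$ proves Theorem \ref{thm:technical}(i).

\subsection*{Case II: $\kappa > 1$}
Now $w_\pm = 1/2$. Fix $\chi$. By the Selberg--Delange method, the sum over $l$ in $M(1/2, 1)$ is asymptotic to $c_\chi Yf^{-\kappa}L^{-1/2}$ for some $c_\chi > 0$. The corresponding sum in $M(1/2, \chi_{-4})$ is $o(YL^{-1/2})$, because $\chi_{-4}$, $\chi_{-4}\chi$ and $\chi_{-4}\overline{\chi}$ are all non-trivial.

To sum over $\chi$ we need a uniform bound. For $x \geq 2$ we have
\[
\mathrm{Re} \sum_{p \leq x} \frac{\chi(p)}{p} = \log|L(1 + 1/\log x, \chi)| + O(1) \leq \log\log 9f + O(1).
\]
The standard upper bound for non-negative multiplicative functions \cite[Chapter III.3]{Ten} then shows that both sums over $l \leq x$ are $O(x(\log 2x)^{-1/2}\log 9f)$. So the characters with $f^\kappa > Y^{1/2}$ contribute a smaller power of $Y$. For the others we may use dominated convergence, since $\sum_\chi f^{-\kappa}\log 9f$ converges.

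By the Chebotarev density theorem there is a cubic character of prime conductor with any prescribed values at $2$ and $3$. Hence the sum over $\chi$ is non-empty, and the leading constant is positive. With \eqref{eq:osc}, this proves Theorem \ref{thm:technical}(ii). \qed

\section{Explicit constants}
\label{sec:explicit}
\subsection{Quartic fields}
We prove Theorem \ref{thm:main}. Take $S = \{\infty, 2, 3\}$ and $t = 0$. By Theorem \ref{thm:crit} we must impose that $\phi_v$ has cyclic image for $v \in S$. Every non-trivial element of $A_4$ has two orbits on four points. So the quartic field attached to $\phi$ has discriminant $d(\phi_2)d(\phi_3)(f(\phi)n_S(\phi))^2$, where $d(\phi_p)$ is the power of $p$ in the discriminant of the local quartic algebra.

We apply Theorem \ref{thm:technical}(i) to each choice of conjugacy classes at $S$, with $Y = (X/d(\phi_2)d(\phi_3))^{1/2}$, and divide by $24$. Since $\Gamma(3/2) = \sqrt{\pi}/2$ and $\log Y = \frac{1}{2}\log X + O(1)$, we obtain the asymptotic formula of Theorem \ref{thm:main} with
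\[
C = \frac{\tau_\infty}{\sqrt{2\pi}} \prod_p \tau_p \left(1 - \frac{1}{p}\right)^{3/2}.
\]
Here $\tau_\infty = 4/12$ and $\tau_p = 1 + (3 + 2\chi_{-3}(p))/(2p)$ for $p \geq 5$. For $p \in \{2, 3\}$ we have $\tau_p = \frac{1}{12}\sum d(\phi_p)^{-1/2}$, the sum running over the $\phi_p$ with cyclic image.

At each of these two primes there are $12$ unramified homomorphisms. The group $A_4$ has three subgroups of order $2$ and four of order $3$. The field $\Q_2$ has two quadratic characters of conductor $4$, four of conductor $8$, and no ramified cubic character. The field $\Q_3$ has two quadratic characters of conductor $3$ and six cubic characters of conductor $9$. In every case $d(\phi_p)$ is the square of the conductor. Hence
\[
\tau_2 = \frac{1}{12}\left(12 + 3\left(\frac{2}{4} + \frac{4}{8}\right)\right) = \frac{5}{4}, \qquad \tau_3 = \frac{1}{12}\left(12 + 3 \cdot \frac{2}{3} + 4 \cdot \frac{6}{9}\right) = \frac{25}{18}.
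\]
The expression $1 + (3 + 2\chi_{-3}(p))/(2p)$ equals $5/4$ at $p = 2$ and $3/2$ at $p = 3$. The stated value of $C$ follows, since $\frac{1}{3} \cdot \frac{25}{18} \cdot \frac{2}{3} = \frac{25}{81}$. \qed

\subsection{Sextic and Galois fields}
We prove Theorem \ref{thm:galois}. Up to factors depending only on $\phi_2$ and $\phi_3$, the sextic field attached to $\phi$ has discriminant $(f^2n_S)^2$, and the Galois field has discriminant $(f^{4/3}n_S)^6$. The result follows from Theorem \ref{thm:crit} and Theorem \ref{thm:technical}(ii), with $\kappa = 2$ and $\kappa = 4/3$ respectively. \qed

\subsection{Tetrahedral newforms}
We prove Theorem \ref{thm:forms}. Every projective Artin representation of $G_\Q$ lifts to a linear one, uniquely up to twist, by a theorem of Tate \cite[\S 6]{Serre}. Odd tetrahedral Artin representations correspond to tetrahedral newforms, by Deligne--Serre \cite{DS} and Langlands \cite{Lan}. The subgroups of $\mathrm{PGL}_2(\mathbb{C})$ isomorphic to $A_4$ are all conjugate, and they have normaliser $S_4$. So each twist class corresponds to exactly $24$ elements $\phi \in \Epi(G_\Q, A_4)$ with $\phi_\infty \neq 1$.

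By \cite[\S 6]{Serre}, the least level in the twist class is $\prod_p p^{m(\phi_p)}$, where $m(\phi_p)$ is the least conductor exponent of a lift of $\phi_p$. For a tamely ramified $\phi_p$ this exponent is $1$ if the image is cyclic and $2$ otherwise.

Let $b$ be the product of the primes $p \geq 5$ at which the image of $\phi_p$ is not cyclic. By \eqref{eq:crude} and Theorem \ref{thm:torsion}, the twist classes with $b > (\log X)^{10}$ number
\[
\ll \sum_{b > (\log X)^{10}} \sum_{n \leq X} 4^{\omega(bn)} \frac{X}{b^2n} \ll X.
\]

For each smaller $b$ we apply Theorem \ref{thm:technical}(i) with $t = 0$ and $s = 6b$. We take $\Sigma_\infty$ to be the three non-trivial homomorphisms, and for $p \mid b$ we take $\Sigma_p$ to be the six surjections $G_p \to V$. We fix conjugacy classes at $2$ and $3$, and put $Y = X/(2^{m(\phi_2)}3^{m(\phi_3)}b^2)$. The error terms add up to $O(X(\log X)^\epsilon)$, and $(\log Y)^{1/2} = (\log X)^{1/2} + O(1)$. Summing over $b$ and dividing by $24$ gives the theorem with
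\[
C_{\text{tet}} = \frac{1}{4\sqrt{\pi}} \prod_p \tau'_p \left(1 - \frac{1}{p}\right)^{3/2}, \qquad \tau'_p = \frac{1}{12} \sum_{\phi_p \in \Hom(G_p, A_4)} p^{-m(\phi_p)}.
\]
For $p \geq 5$ the local factor is $\tau'_p = 1 + \frac{3 + 2\chi_{-3}(p)}{2p} + \frac{1}{2p^2}$. \qed

\end{document}
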